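\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}

\title{Rationality of the universal $K3$ surface of genus $21$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
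We describe the general polarized $K3$ surface of genus $21$ as the zero locus of a section of a vector bundle on the moduli space of $4\times3$ matrices of linear forms in three variables. From this model we deduce that the universal $K3$ surface of genus $21$ is rational.
\end{abstract}

\maketitle

\section{Introduction}

Projective models of $K3$ surfaces are the main source of information about their moduli spaces in low degree. Let $\FF_g$ be the moduli space of complex $K3$ surfaces with a primitive ample class of degree $2g-2$, and let $\FF_{g,n}$ be the moduli space of such surfaces with $n$ marked points. Thus $\FF_{g,1}$ is the universal $K3$ surface. Gritsenko, Hulek and Sankaran \cite{G-H-S} showed that $\FF_g$ is of general type for $g>62$, so the general member can be given by equations with free parameters for only finitely many $g$.

Beyond the classical cases $g\le5$, Mukai found such equations for $g\le10$ and $g=12,13,16,18,20$ (\cite{Mu88}, \cite{Mu92a}, \cite{Mu92b}, \cite{Mu06}, \cite{Mu16}). In his models the surface is cut out by a section of a vector bundle on a fixed Fano variety. The space $\FF_g$ is also unirational for $g=11$ \cite{Mu96}, $g=14$ \cite{Nu} and $g=22$ \cite{F-V2}, by way of curves or cubic fourfolds. Farkas and Verra \cite{F-V1} proved that $\FF_{14,1}$ is rational, and Di Tullio \cite{DT} did the same for $\FF_{8,1}$.

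This article deals with genus $21$, which is missing from these lists.

\begin{theorem}\label{main}
The universal $K3$ surface $\FF_{21,1}$ is rational. In particular, $\FF_{21}$ is unirational.
\end{theorem}

The theorem rests on a model of Mukai's type, which to our knowledge is the first one beyond genus $20$. Let $M$ be the moduli space of stable $4\times3$ matrices of linear forms on $\PP^2$. It is a smooth Fano variety of dimension $12$, birational to the Hilbert scheme of six points of $\PP^2$. It has tautological bundles $E$ and $F$, of ranks $4$ and $3$, whose common determinant $\OO_M(1)$ generates $\Pic M$.

\begin{theorem}\label{model}
The zero locus in $M$ of a general section of $E\oplus F^{\oplus2}$, polarized by $\OO_M(1)$, is a $K3$ surface of genus $21$. The general member of $\FF_{21}$ is obtained in this way.
\end{theorem}

Concretely, one fixes a cubic $f$ in the dual plane and a suitable $10$-dimensional space $W$ of linear syzygies among cubics. The surface is the closure of the family of six-point sets which are apolar to $f$ and whose syzygies lie in $W$.

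The closest earlier work is Mukai's model of genus $16$ \cite{Mu16}, which lives on the moduli space of $3\times2$ matrices of linear forms on $\PP^3$. We owe to it the idea of using such an ambient space, with one tautological bundle rigid on the surface and the other moving in a two-dimensional family. We also mention that blow-ups of $K3$ surfaces of degree $40$ occur among the smooth surfaces of degree $11$ in $\PP^4$ (\cite{D-E-S}, \cite{Po}). We do not use them, and have not examined whether they give a second route to the unirationality of $\FF_{21}$.

Our plan is to show that the period map
\[
\mathcal{P}\colon U/\PGL_3\dashrightarrow\mathcal{M}
\]
has degree $1$, where $U$ is the space of pairs $(f,W)$ and $\mathcal{M}$ is the moduli space of $K3$ surfaces $(S,h)$ of genus $21$ equipped with a stable sheaf of Mukai vector $(4,h,5)$. Mukai duality identifies $\mathcal{M}$ birationally with $\FF_{21,1}$, and the quotient $U/\PGL_3$ is handled by the no-name lemma.

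Since $M$ is not homogeneous, Bott's theorem is not available for computing the cohomology of the zero loci. We work instead with the generic zero locus over the function field of the parameter space. Its Picard group is generated by $\OO(1)$, because the universal zero locus is essentially a vector bundle over $M$; the same structure is exploited for Chow groups in \cite{P-S-Y}. The stability arguments of Lazarsfeld \cite{La} and Mukai \cite{Mu87} then apply. Together with one enumerative calculation, they determine both the genus and the cohomology. No computer calculation is involved.

We do not know whether $\FF_{21}$ itself is rational or stably rational. Our construction needs the choice of $E$, which varies in a $K3$ surface.

In \S\ref{sec:prelim} we collect the facts we need about $M$. The zero loci are introduced in \S\ref{sec:zero} and identified in \S\ref{sec:generic}. Both theorems are proved in \S\ref{sec:rational}.

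We work over $\C$. Projective spaces parametrize lines, quotients are rational quotients, and $\sim$ denotes birational equivalence. For a sheaf $G$ on a $K3$ surface we write $v(G)=(\rk G,\,c_1(G),\,\ch_2(G)+\rk G)$. If $v(G)=(r,l,s)$, then $\chi(G)=r+s$ and $v(G)^2=l^2-2rs=-\chi(G,G)$.

\section{Preliminaries}\label{sec:prelim}

Let $V$ be the $3$-dimensional space of linear forms on $\PP^2=\PP(V^*)$, with basis $x_1,x_2,x_3$. We put
\[
R_k=\Sym^kV,\qquad \Sigma=\ker(R_3\otimes V\to R_4).
\]
Then $\dim R_3=10$ and $\dim\Sigma=15$.

\subsection{Kronecker modules}

We regard a $4\times3$ matrix of linear forms as a linear map $\varphi\colon\C^3\to\C^4\otimes V$. A \emph{submodule} is a pair of subspaces $D'\subset\C^3$, $A'\subset\C^4$ with $\varphi(D')\subset A'\otimes V$. We call $\varphi$ \emph{stable} if $\dim A'>\dim D'$ for every submodule with $D'\neq0$. The group
\[
\Gamma=\{(g,g')\in\GL_3\times\GL_4\mid\det g=\det g'\}\simeq(\GL_3\times\GL_4)/\C^\times
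\]
acts freely on the stable matrices. Since $3$ and $4$ are coprime, the quotient $M$ is smooth and projective, of dimension $12$ (\cite{Dr}, \cite{Ki}).

The representations $\C^3$ and $\C^4$ of $\Gamma$ descend to bundles $D$ and $A$ on $M$, with $\det D=\det A$ and with a universal map $\varphi\colon D\to A\otimes V$. We set
\[
E=A^*,\qquad F=D^*,\qquad \OO_M(1)=\det E=\det F.
\]
The characters of $\Gamma$ are the powers of $\det$, so $\OO_M(1)$ generates $\Pic M$. The tangent bundle of the quotient fits into an exact sequence
\begin{equation}\label{tangent}
0\to\OO_M\to\mathcal{E}nd(D)\oplus\mathcal{E}nd(A)\to\mathcal{H}om(D,A)\otimes V\to T_M\to0,
\end{equation}
which gives $K_M=\OO_M(-3)$.

The signed maximal minors of $\varphi$ define a map $\mu\colon A\to R_3\otimes\OO_M$. The columns of $\varphi$ are syzygies among these minors, so we also have
\[
\sigma=(\mu\otimes1)\circ\varphi\colon D\to\Sigma\otimes\OO_M.
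\]

\begin{lemma}\label{generation}
The map $\sigma$ is injective on every fiber. The map $\mu$ is injective on the fibers outside a closed set $B$ of dimension at most $5$, and has rank $3$ along $B$.
\end{lemma}

\begin{proof}
A stable $\varphi$ is injective, so $\sigma$ is injective wherever $\mu$ is. Suppose that $\mu(a)=0$ with $a\neq0$. Then the $3\times3$ matrix $\C^3\to(\C^4/\C a)\otimes V$ has determinant zero. A linear space of singular $3\times3$ matrices either maps some subspace into one of smaller dimension, or is equivalent to the space of all skew matrices \cite{E-H}. Stability excludes the first case.

Hence we may assume that three rows of $\varphi$ form the Koszul matrix of $x_1,x_2,x_3$. Let $(l_1,l_2,l_3)$ be the last row and put $q=\sum x_il_i$. Two rows with the same $q$ differ by a combination of the first three rows. So $q\ne0$ by stability, and the point of $M$ depends only on $[q]\in\PP(R_2)=\PP^5$. The minors are $x_1q,x_2q,x_3q,0$ up to sign. The columns give $q$ times the three Koszul relations, and these are independent.
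\end{proof}

In particular $F$ is globally generated, so $\OO_M(1)$ is the ample generator of $\Pic M$. Every $f\in R_3^*$ gives a section $f\circ\mu$ of $E$, and every $s\in\Sigma^*$ gives a section $s\circ\sigma$ of $F$. We denote these sections again by $f$ and $s$.

\subsection{Six points in the plane}

Let $Z=\{p_1,\dots,p_6\}\subset\PP^2$ be six points, no three on a line and not all on a conic. The ideal $I_Z$ is generated by the maximal minors of its Hilbert--Burch matrix, a $4\times3$ matrix of linear forms. This matrix is stable, since otherwise its minors would have a common factor. Such sets $Z$ therefore form a dense open subset $M^\circ\subset M\setminus B$. By means of $\mu$ and $\sigma$ we identify
\[
A_Z=I_Z(3)\subset R_3,\qquad D_Z=\Sigma\cap(A_Z\otimes V).
\]
The matrix $\varphi(p)\colon D_Z\to A_Z$ is injective for $p\notin Z$, and has a one-dimensional kernel for $p\in Z$. The cubics in $A_Z$ embed the blow-up of $Z$ as a smooth cubic surface $Y_Z\subset\PP(A_Z^*)$.

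\begin{lemma}\label{two points}
Fix $Z\in M^\circ$ and $(i,j)\neq(0,0)$. The set of $Z'\in M^\circ$ with $\dim(A_Z\cap A_{Z'})=i$ and $\dim(D_Z\cap D_{Z'})=j$ has dimension less than $12-i-2j$.
\end{lemma}

\begin{proof}
Put $A'=A_Z\cap A_{Z'}$. Since $D_Z\cap D_{Z'}\subset A'\otimes V$, stability gives $j\le i-1$. So it is enough to bound the dimension by $10,7,4,1$ for $i=1,2,3,4$ respectively.

The set $Z'$ lies in the base locus of $A'$. Away from $Z$, this base locus is contained in the section of $Y_Z$ by a linear space $\Lambda$ of codimension $i$. If $i=1$, there are three parameters for $A'$ and six for $Z'$. If $i=2$ and $\Lambda\not\subset Y_Z$, the base locus is finite and there are four parameters for $A'$. If $\Lambda$ is one of the $27$ lines, there are at most six parameters for $Z'$. If $i=3$, the base locus is finite and there are three parameters for $A'$. If $i=4$, then $Z'=Z$.
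\end{proof}

For a section $u$ of a bundle $G$ vanishing at $Z$, we write $du\colon T_ZM\to G_Z$ for its derivative.

\begin{lemma}\label{first order}
Let $Z\in M^\circ$ be general.

$(1)$ Let $f,f'\in R_3^*$ vanish at $Z$, with $f$ general among such elements. If $df'=\theta\circ df$ for some $\theta\in\End(E_Z)$, then $f'\in\C f$.

$(2)$ If $s\in\Sigma^*$ vanishes at $Z$ and $ds=0$, then $s=0$.
\end{lemma}

\begin{proof}
(1) Write $f=\sum c_i\,\mathrm{ev}_{p_i}$ and $f'=\sum c_i'\,\mathrm{ev}_{p_i}$, where all $c_i\ne0$. We have $T_ZM=\bigoplus_iT_{p_i}\PP^2$. On the $i$-th summand $df=-c_i\tau_i$ and $df'=-c_i'\tau_i$, where $\tau_i\colon T_{p_i}\PP^2\to A_Z^*$ is differentiation of cubics at $p_i$. The image of $\tau_i$ is the cone over the $i$-th exceptional line of $Y_Z$, and $\theta$ acts on it by the scalar $c_i'/c_i$. These six planes in $A_Z^*\simeq\C^4$ are pairwise complementary. Hence each one is the graph of an isomorphism between any two others, and the six scalars coincide.

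(2) Let $\sum g_k\otimes x_k$ be an element of $D_Z$. The cubics $g_1,g_2,g_3$ are linearly dependent only if this element lies in one of the six lines $\ker\varphi(p_i)$. If they are independent, their common zero set is finite, as in the case $i=3$ above. That set contains every $Z'$ for which $D_{Z'}$ contains the given element. Thus the map to $\Sigma$ from the total space of $D$ is generically finite. Both spaces have dimension $15$, so the differential is surjective at a general point of $D_Z$. The assumptions say that $s$ annihilates the image of this differential.
\end{proof}

\section{The zero loci}\label{sec:zero}

Let $T=R_3^*\oplus\Sigma^*\oplus\Sigma^*$, a vector space of dimension $40$. Each $(f,s_1,s_2)\in T$ gives a section of $N=E\oplus F^{\oplus2}$. We denote its zero scheme by $S$, and the universal zero scheme by $\cS\subset T\times M$.

\subsection{Irreducibility}

\begin{proposition}\label{irreducible}
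For general $(f,s_1,s_2)$, the scheme $S$ is a smooth irreducible surface with trivial canonical bundle, disjoint from $B$. Moreover $H^0(S,A)=H^0(S,D)=0$.
\end{proposition}

\begin{proof}
By Lemma \ref{generation}, the part of $\cS$ over $M\setminus B$ is a vector bundle of rank $30$, hence smooth and irreducible of dimension $42$. The part over $B$ has dimension at most $5+31<40$. So a general $S$ avoids $B$, and is either empty or smooth of pure dimension $2$. Its canonical bundle is trivial because $\det N=\OO_M(3)$.

Let $\cS^\circ$ be the part of $\cS$ over $M^\circ$. The fiber of $\cS^\circ\times_T\cS^\circ$ over $(Z,Z')$ is a vector space of dimension $20+i+2j$, with $i,j$ as in Lemma \ref{two points}. By that lemma, $\cS^\circ\times_T\cS^\circ$ consists of an irreducible open set of dimension $44$, on which $i=j=0$, and a complement of smaller dimension.

If the image of $\cS^\circ$ in $T$ has dimension $m$, this fiber product has dimension at least $84-m$. Hence $m=40$. The generic fiber of $\cS^\circ\times_T\cS^\circ\to T$ then has pure dimension $4$, so it is irreducible. This means that the generic fiber of $\cS^\circ\to T$ is geometrically irreducible. It is dense in the generic fiber of $\cS\to T$, so a general $S$ is irreducible.

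Finally, $S$ contains two points $Z,Z'$ with $A_Z\cap A_{Z'}=0$ and $D_Z\cap D_{Z'}=0$. A section of $A\subset R_3\otimes\OO_S$ or of $D\subset\Sigma\otimes\OO_S$ is constant, so it is zero.
\end{proof}

\subsection{A Chern number}

We next count the members of $S$ passing through a given point of the plane.

\begin{proposition}\label{three}
For general $S$ we have $c_2(E|_S)-c_2(F|_S)=3$.
\end{proposition}

\begin{proof}
Fix $p\in\PP^2$, with ideal $I_p=(l_1,l_2)$. Let $M_p\subset M$ be the degeneracy scheme of $\varphi(p)\colon D\to A$. Its inverse image in the space of matrices is open in the product of a generic determinantal variety and an affine space. So $M_p$ is integral of codimension $2$. The part of $\cS$ over $M_p\setminus B$ is therefore integral of dimension $40$. It follows that for general $S$ the scheme $S\cap M_p$ is finite, reduced and contained in $M^\circ$. By Porteous' formula its length is $c_2(A-D)=c_2(E)-c_2(F)$. We compute this length in three steps.

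\emph{Step 1: a pencil of conics.} For $q\in R_2$ put $\kappa(q)=l_2q\otimes l_1-l_1q\otimes l_2\in\Sigma$, and consider the linear equations
\begin{equation}\label{pencil}
f(l_1q)=f(l_2q)=s_1(\kappa(q))=s_2(\kappa(q))=0.
\end{equation}
For general $(f,s_1,s_2)$ they define a pencil $\{q_t\}_{t\in\PP^1}$ with four distinct base points. Since this is an open condition, one example suffices. Take $l_i=x_i$ and let $f$ be the coefficient of $x_1x_2x_3$. The first two equations then define $\langle x_1^2,x_2^2,x_3^2,x_1x_2\rangle$. As $\kappa$ is injective, we can choose $s_1,s_2$ to cut out $\langle x_1^2-x_3^2,\,x_2^2-x_3^2\rangle$ in this space.

Let $(m_1,m_2)$ be the ideal of one base point, and write $q_t=m_1b_t-m_2a_t$ with $a_t,b_t\in V$ linear in $t$. Consider the matrices
\begin{equation}\label{block}
\varphi=\begin{pmatrix}
l_1&\alpha_1&\alpha_2\\ l_2&\beta_1&\beta_2\\ 0&m_1&a_t\\ 0&m_2&b_t
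\end{pmatrix},\qquad \alpha_i,\beta_i\in V.
\end{equation}
These are the extensions of the lower right block $\psi_t$ by the upper left $2\times1$ block. Put $w_i=l_1\beta_i-l_2\alpha_i\in I_p(2)$; it determines $(\alpha_i,\beta_i)$ up to a multiple of $(l_1,l_2)$. Allowing also for row operations, we find that the extension class is the image $w$ of $(w_1,w_2)$ in
\[
\cW_t=I_p(2)^{\oplus2}\big/\bigl(I_p(1)\cdot(m_1,a_t)+I_p(1)\cdot(m_2,b_t)\bigr).
\]
Since $q_t\neq0$, these spaces form a vector bundle
\[
\cW=\operatorname{coker}\bigl(\OO^{\oplus4}\to\OO^{\oplus5}\oplus\OO(1)^{\oplus5}\bigr)
\]
on $\PP^1$, of rank $6$ and degree $5$.

The signed minors of \eqref{block} are, up to a common sign,
\[
l_2q_t,\quad -l_1q_t,\quad g_3=b_tw_1-m_2w_2,\quad g_4=m_1w_2-a_tw_1.
\]
The columns give the syzygies $\kappa(q_t)$ and
\begin{align*}
\sigma_1&=l_2q_t\otimes\alpha_1-l_1q_t\otimes\beta_1+g_3\otimes m_1+g_4\otimes m_2,\\
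\sigma_2&=l_2q_t\otimes\alpha_2-l_1q_t\otimes\beta_2+g_3\otimes a_t+g_4\otimes b_t.
\end{align*}
By \eqref{pencil}, the six numbers $f(g_3)$, $f(g_4)$, $s_k(\sigma_1)$, $s_k(\sigma_2)$ depend only on $w$, and do so linearly. When $(\alpha_1,\beta_1)$ has degree $0$ in $t$ and $(\alpha_2,\beta_2)$ has degree $1$, the expressions $g_3,g_4,\sigma_1$ have degree $1$ and $\sigma_2$ has degree $2$. We thus obtain a map
\[
\Theta\colon\cW\to\OO(1)^{\oplus4}\oplus\OO(2)^{\oplus2},
\]
and $\det\Theta$ is a section of $\OO(8-5)=\OO(3)$. Let $\Delta\subset\PP(\cW)$ be the scheme defined by $\Theta(w)=0$.

\emph{Step 2: the points of $\Delta$ are stable matrices.} Let $w\neq0$, and suppose that \eqref{block} has a submodule with $0<\dim D'$ and $\dim A'\le\dim D'$. Nonzero submodules of the upper left block satisfy $\dim A'>\dim D'$. Those of $\psi_t$ satisfy $\dim A'\ge\dim D'$, because $\det\psi_t\ne0$. Hence our submodule maps isomorphically onto a submodule of $\psi_t$ with $\dim A'=\dim D'$. This is not all of $\psi_t$, since $w\neq0$. So both dimensions are $1$, and $q_t$ is reducible.

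Write $q_t=uv$, where the line $u=0$ contains the chosen base point and the line $v=0$ does not. After constant row and column operations we have
\[
\psi_t=\begin{pmatrix}u&0\\ z&v\end{pmatrix},
\]
with $u,v,z$ a basis of $V$. The only submodule of $\psi_t$ of dimensions $(1,1)$ is given by its last column. The extension splits over it, so we may take $\alpha_2=\beta_2=0$. Then $w_1$ is a nonzero element of the $3$-dimensional space $I_p(2)/uI_p(1)$, and $g_3=vw_1$, $g_4=0$. Thus $g_3\notin q_tI_p(1)$, and consequently $\sigma_1\notin\C\kappa(q_t)$.

The equations \eqref{pencil} for $q=uv$, together with $f(g_3)=s_1(\sigma_1)=s_2(\sigma_1)=0$, are therefore seven independent linear conditions on $T$. They depend only on $([u],[v],[w_1])$, that is, on six parameters. For a general point of $T$ they have no solution.

\emph{Step 3: the count.} By Step 2, the matrices \eqref{block} define a morphism $\Delta\to S\cap M_p$. We claim that it is an isomorphism.

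Let $Z\in S\cap M_p$. The kernel of $\varphi(p)$ gives a column whose entries span $I_p(1)$. So the matrix of $Z$ is an extension of a $2\times2$ matrix $\psi$ by the upper left block of \eqref{block}. The conic $q=\det\psi$ satisfies \eqref{pencil}, so $q=q_t$ for some $t$. It contains $Z\setminus\{p\}$, so it is smooth. All $2\times2$ linear determinantal representations of a smooth conic are equivalent, and therefore $\psi\simeq\psi_t$. This proves surjectivity.

The same procedure recovers $(t,[w])$ from the point of $M_p\cap M^\circ$, and does so in families. Indeed, $\ker\varphi(p)$ determines the two blocks, $\det\psi$ determines $t$, and the extension class is determined up to a unit because both blocks have only scalar automorphisms. So our morphism is a surjective monomorphism onto a finite reduced scheme, which proves the claim.

In particular $\Delta$ is finite, so $\Theta$ has corank at most $1$ everywhere. Then $\Delta$ projects isomorphically onto the zero scheme of $\det\Theta$, which has length $3$.
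\end{proof}

\section{The generic zero locus}\label{sec:generic}

Let $K=\C(T)$, and let $X$ be the generic fiber of $\cS\to T$. In this section $S$ denotes $X\otimes_K\overline{K}$. We keep the letters $E,F$ for the restrictions of these bundles, and put $h=c_1(\OO_X(1))$. Since $X$ is a localization of a vector bundle over $M\setminus B$, we have
\begin{equation}\label{pic}
\Pic X=\Z h.
\end{equation}
We make no assumption on $\Pic S$. The generic point of $X$ is the generic point of that vector bundle, so Lemma \ref{first order} applies at a general point of $S$.

\subsection{Stability over $K$}

By \eqref{pic}, a torsion-free sheaf $G$ on $X$ has $c_1(G)=kh$ for an integer $k$, which we call its degree. We say that $G$ is \emph{$K$-stable} if it is slope stable with respect to subsheaves defined over $K$.

\begin{lemma}\label{stability}
Let $G$ be a vector bundle on $X$.

$(1)$ If $G$ is globally generated of degree $1$ and $H^0(G^*)=0$, then $G$ is $K$-stable.

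$(2)$ If $G$ is $K$-stable, then $G_{\overline K}=G_1\oplus\dots\oplus G_m$ with $G_i$ slope stable. The isomorphism classes of the $G_i$ form one Galois orbit and occur with equal multiplicities. In particular $m$ divides $\rk G$, $c_1(G)\cdot h$ and $\chi(G)$.
\end{lemma}

\begin{proof}
(1) Let $G''$ be a torsion-free quotient of rank $r$ with $0<r<\rk G$. General sections give an injection $\OO_X^{\oplus r}\to G''$, so $\deg G''\ge0$. If the degree is $0$, this map is an isomorphism in codimension $1$, and we get a nonzero map $G\to\OO_X$. Hence $G''$ has slope at least $1/r>1/\rk G$.

(2) The Harder--Narasimhan filtration and the socle of $G_{\overline K}$ are Galois invariant, so they descend to $K$. Therefore $G_{\overline K}$ is slope polystable (see \cite[\S\S1.3--1.6]{H-L}). The sum of the isotypic components in one Galois orbit also descends, so there is only one orbit.
\end{proof}

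By Lemma \ref{generation} and Proposition \ref{irreducible}, part (1) applies to $E$ and $F$. Comparing slopes, we get
\begin{equation}\label{homFE}
\Hom(F,E)=0.
\end{equation}

The map $(df,ds_1,ds_2)\colon T_M|_S\to N|_S$ is surjective with kernel $T_S$. So if a section $u$ of a bundle $G$ on $M$ vanishes on $S$, then along $S$ we have
\begin{equation}\label{derivative}
du=\theta_0\circ df+\theta_1\circ ds_1+\theta_2\circ ds_2
\end{equation}
with $\theta_0\in\Hom(E,G|_S)$ and $\theta_1,\theta_2\in\Hom(F,G|_S)$.

\begin{lemma}\label{span}
The kernel of $R_3^*\otimes\overline K\to H^0(S,E)$ is spanned by $f$. The rank $5$ bundle $Q=(\ker f\otimes\OO_X)/A$ is $K$-stable.
\end{lemma}

\begin{proof}
If $f'$ vanishes on $S$, then $df'=\theta_0\circ df$ by \eqref{homFE} and \eqref{derivative}. Lemma \ref{first order} (1) shows that $f'$ is a multiple of $f$. This says that $H^0(Q^*)=0$, so Lemma \ref{stability} (1) applies to $Q$.
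\end{proof}

\subsection{The genus}

\begin{proposition}\label{genus}
The surface $S$ is a $K3$ surface, and $h$ is primitive in $\Pic S$ with $h^2=40$. The bundles $E$ and $F$ are slope stable on $S$, with $v(E)=(4,h,5)$ and $v(F)=(3,h,7)$.
\end{proposition}

\begin{proof}
Put $n=\ch_2(F)$ and $n'=\ch_2(E)$. Proposition \ref{three} gives $n'=n-3$. From \eqref{tangent} we obtain
\[
-c_2(S)=\ch_2(T_S)=3(4n+3n'-h^2)-(6n-h^2)-(8n'-h^2)-n'-2n=4n-h^2.
\]
Since $K_S$ is trivial, $S$ is an abelian surface or a $K3$ surface. In the first case $4n=h^2>0$, contrary to Bogomolov's inequality $6n\le h^2$ for the semistable bundle $F$. So $S$ is a $K3$ surface, $n$ is an integer, and $h^2=4n+24$. The invariants of our three bundles are as follows.
\[
\begin{array}{c|ccc}
 & v & \chi & v^2\\ \hline
E & (4,h,n+1) & n+5 & 16-4n\\
F & (3,h,n+3) & n+6 & 6-2n\\
Q & (5,h,8-n) & 13-n & 14n-56
\end{array}
\]
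By Serre duality, every bundle $G$ on $S$ satisfies
\begin{equation}\label{mukai}
v(G)^2\ge-2\dim\End(G).
\end{equation}
So a $K$-stable bundle with $v^2<-2$ has $m>1$ in Lemma \ref{stability} (2).

Suppose that $n<4$. Then $v(Q)^2<-2$, so $m=5$ for $Q$. Hence $5$ divides both $13-n$ and $4n+24$, which is impossible.

Suppose that $n>4$. Then $m>1$ for both $E$ and $F$, so $n+5$ is even and $n+6$ is divisible by $3$. Thus $n$ is odd and $n\ge9$. The bundle $F$ is a sum of three line bundles of the same slope, which are either pairwise non-isomorphic or all isomorphic. In the first case $v(F)^2\ge-6$ by \eqref{mukai}, so $n\le6$. In the second case $v(F)^2=-18$, so $n=12$. Both are contradictions.

Therefore $n=4$ and $h^2=40$. Now $\chi(E)=9$ and $\chi(F)=10$ are prime to the respective ranks, so $m=1$ for both bundles.

If $h$ is not primitive, then $h=2L$ with $L^2=10$. The class $L$ is Galois invariant. The obstruction in $\mathrm{Br}(K)$ to its descent is killed by $2$, because $h$ descends. It is also killed by $h^0(L)=7$, because $|L|$ descends to a Severi--Brauer variety of dimension $6$ representing it. Hence $L\in\Pic X$, contrary to \eqref{pic}.
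\end{proof}

\subsection{Cohomology}

\begin{lemma}\label{vanishing}
We have $h^0(E)=9$, $h^0(F)=10$ and $\dim\Hom(E,F)=3$.
\end{lemma}

\begin{proof}
These numbers are $\chi(E)$, $\chi(F)$ and $\chi(E,F)=4\cdot7+3\cdot5-40$. The groups $H^2(E)$, $H^2(F)$ and $\Ext^2(E,F)$ vanish by stability and Serre duality. It remains to show that $\Ext^1(E,\OO_X)$, $\Ext^1(F,\OO_X)$ and $\Ext^1(F,E)$ are zero, which we may check over $K$.

Let $G$ be a nonsplit extension of $E$ or $F$ by $\OO_X$. It is globally generated because $H^1(\OO_X)=0$, and $H^0(G^*)=0$. So it is $K$-stable. Since $h$ is primitive, its summands over $\overline K$ have multiplicity one, and \eqref{mukai} gives $v(G)^2\ge-2\rk G$. But $v(G)$ is $(5,h,6)$ or $(4,h,8)$, of square $-20$ or $-24$.

Now let $0\to E\to G\to F\to0$ be nonsplit. We claim that $G$ is $K$-stable. Let $G'$ be a proper saturated subsheaf of slope at least $2/7$; it is locally free. The sheaf $G'\cap E$ has degree at most $1$, and at most $0$ unless its rank is $4$. The image of $G'$ in $F$ has degree at most $1$, and at most $0$ unless its rank is $3$. Since $\rk G'<7$, we get $\deg G'=1$, and then $\rk G'\le3$. It follows that $G'\to F$ is an injection of bundles of the same rank and degree. So it is an isomorphism and the sequence splits, which proves the claim. As $\chi(G)=19$ is prime to $7$, the bundle $G$ is stable over $\overline K$. But $v(G)=(7,2h,12)$ has square $-8$, contrary to \eqref{mukai}.
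\end{proof}

For $p\in V^*$, the tensor $f\otimes p$ restricts to an element of $\Sigma^*$. The corresponding section of $F$ is $\varphi(p)^t\circ f$, so it vanishes on $S$.

\begin{proposition}\label{recovery}
Over $\overline K$ the following hold.

$(1)$ The map $V^*\to\Hom(E,F)$, $p\mapsto\varphi(p)^t$, is an isomorphism.

$(2)$ The kernel of $R_3^*\to H^0(E)$ is spanned by $f$.

$(3)$ The kernel of $\Sigma^*\to H^0(F)$ is spanned by $f\otimes V^*$, $s_1$ and $s_2$.
\end{proposition}

\begin{proof}
For $p\neq0$ the matrix $\varphi(p)$ is nonzero at every point of $M^\circ$. So (1) follows from Lemma \ref{vanishing}. Part (2) is Lemma \ref{span}.

Let $s\in\Sigma^*$ vanish on $S$, and apply \eqref{derivative}. The maps $\theta_1,\theta_2$ are scalars because $F$ is stable, and $\theta_0=\varphi(p)^t$ for some $p$ by (1). Then $s-f\otimes p-\theta_1s_1-\theta_2s_2$ vanishes along $S$ together with its derivative. By Lemma \ref{first order} (2) it is zero.
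\end{proof}

The conclusions of Propositions \ref{genus} and \ref{recovery} spread out to a dense open subset of $T$. They therefore hold for the complex surface defined by a general $(f,s_1,s_2)$.

\section{The rationality of $\FF_{21,1}$}\label{sec:rational}

We regard $f\in R_3^*$ as a cubic form on $V$, and assume from now on that it is smooth. Put
\[
\Sigma_f=\ker(f\otimes1\colon\Sigma\to V).
\]
A nonzero tensor $f\otimes p$ vanishes on $\Sigma$ only if it is symmetric, that is, only if $f$ is a multiple of $p^3$. Hence $\dim\Sigma_f=12$. The scheme $S$ depends only on $[f]$ and on $W=\Sigma_f\cap\ker s_1\cap\ker s_2$. We are led to the Grassmann bundle
\[
U=\{([f],W)\mid f\text{ smooth},\ W\subset\Sigma_f,\ \dim W=10\}.
\]
It has dimension $9+20=29$, is dominated by $T$, and is acted on by $\PGL_3=\PGL(V)$.

\subsection{The period map}

We use the following results of Mukai \cite{Mu87} (see also \cite[Chapters 10 and 16]{Hu}). Let $(S,h)\in\FF_{21}$ and $v=(4,h,5)$. Then $v^2=0$, and since $4$ and $5$ are coprime, Gieseker semistable sheaves with Mukai vector $v$ are stable. Their moduli space $\hat S$ is a $K3$ surface. It carries a universal sheaf, which induces a Hodge isometry between the Mukai lattices of $S$ and $\hat S$ taking $v$ to $(0,0,1)$. In particular $H^2(\hat S,\Z)\simeq v^\perp/\Z v$.

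Let $\mathcal{M}$ be the coarse moduli space of triples $(S,h,E)$ with $(S,h)\in\FF_{21}$ and $[E]\in\hat S$. It is irreducible of dimension $21$. By Proposition \ref{genus}, the assignment $([f],W)\mapsto(S,h,E|_S)$ defines a rational map
\[
\mathcal{P}\colon U/\PGL_3\dashrightarrow\mathcal{M}.
\]

\begin{proposition}\label{degree one}
The period map $\mathcal{P}$ is dominant and has degree $1$.
\end{proposition}

\begin{proof}
We reconstruct a general $([f],W)$, up to $\PGL_3$, from $(S,h,E)$. Two stable bundles $F,F'$ with Mukai vector $(3,h,7)$ satisfy $\chi(F,F')=2$, so they are isomorphic. Thus $(S,h)$ determines $F$.

By Proposition \ref{recovery} (1), the map $\varphi\colon F^*\to E^*\otimes V$ is the canonical map
\[
F^*\to E^*\otimes\Hom(E,F)^*,
\]
up to the choice of an isomorphism $V\simeq\Hom(E,F)^*$. Its minors give $\mu$ and $\sigma$ on $S$, up to a scalar coming from the choice of an isomorphism $\det E\simeq\det F$. By Proposition \ref{recovery} (2) and (3), these maps determine $[f]$ and $W$.

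Hence $\mathcal{P}$ is generically injective. Its source has dimension at least $29-8=21$, so it is also dominant.
\end{proof}

Propositions \ref{genus} and \ref{degree one} prove Theorem \ref{model} for the sections of $N$ coming from $T$. The statement for general sections follows, since smoothness is open and the type of a polarized $K3$ surface is constant in a smooth connected family.

\subsection{Mukai duality}

The next statement is an instance of the duality of \cite{Mu99}. We include the short argument.

\begin{proposition}\label{duality}
The space $\mathcal{M}$ is birational to $\FF_{21,1}$.
\end{proposition}

\begin{proof}
The vector $(0,h,10)\in v^\perp$ defines a class of degree $40$ on $\hat S$. If $\Pic S=\Z h$, the algebraic part of the Mukai lattice has rank $3$ and discriminant $40$ up to sign, for $S$ and hence for $\hat S$. So this class generates $\Pic\hat S$, and after a possible change of sign it is an ample class $\hat h$. We obtain a rational map
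\[
\delta\colon\FF_{21}\dashrightarrow\FF_{21},\qquad (S,h)\mapsto(\hat S,\hat h).
\]
Birationally, $\mathcal{M}$ is the pullback of $\FF_{21,1}$ by $\delta$. It therefore suffices to show that $\delta$ is an involution.

Assume that $\Pic S=\Z h$. The Hodge isometry above takes $(0,0,1)$ to a primitive isotropic algebraic vector on $\hat S$. This vector has rank $4$, because $(0,0,1)\cdot v=-4$. So it equals $(4,k\hat h,5k^2)$ with $k$ odd. Multiplication by $\exp(j\hat h)$ replaces $k$ by $k+4j$, and changing the sign on $H^2$ replaces $k$ by $-k$. Both are Hodge isometries, so we may assume that $k=1$. With $\hat v=(4,\hat h,5)$ we then have a Hodge isometry $H^2(S,\Z)\simeq\hat v^\perp/\Z\hat v$. The Torelli theorem gives $\delta(\hat S,\hat h)=(S,h)$.
\end{proof}

\subsection{The quotient}

\begin{proposition}\label{quotient}
The variety $U/\PGL_3$ is rational.
\end{proposition}

\begin{proof}
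We first find a copy of $V$ inside $\Sigma_f$. Consider the nine linear equations
\[
f(x_i\,\partial g/\partial x_j)=0\qquad(1\le i,j\le3)
\]
in the unknown $g\in R_3$. They say that $g$ annihilates the tangent space to the $\GL(V)$-orbit of $f$. A smooth cubic has finite stabilizer, so there is a unique nonzero solution $g$ up to a scalar. Euler's formula gives $f(g)=0$. Hence
\[
\iota_f(x)=3g\otimes x-\sum_j x\,\frac{\partial g}{\partial x_j}\otimes x_j
\]
defines a linear map $\iota_f\colon V\to\Sigma_f$, which is canonical up to a scalar. If $\iota_f(x)=0$ with $x\ne0$, then $g$ is a multiple of $x^3$. The nine equations then say that $f$ is singular at $x$. So $\iota_f$ is injective.

A general $W$ meets $\iota_f(V)$ in a line $\iota_f(\ell)$, and we obtain a $\PGL_3$-equivariant map
\[
U\dashrightarrow Y=\PP(R_3^*)\times\PP(V),\qquad([f],W)\mapsto([f],\ell).
\]
The subspaces $W$ with $W\cap\iota_f(V)=\iota_f(\ell)$ correspond to the complements of $\iota_f(V)/\iota_f(\ell)$ in $\Sigma_f/\iota_f(\ell)$. They form an affine space under the $18$-dimensional vector space
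\[
\Hom\bigl(\Sigma_f/\iota_f(V),\ \iota_f(V)/\iota_f(\ell)\bigr).
\]
Thus $U$ is birationally a $\PGL_3$-equivariant affine bundle over $Y$. The stabilizer of $[f]$ is finite and acts faithfully on $\PP(V)$, so $\PGL_3$ acts on $Y$ with trivial generic stabilizer. The affine bundle therefore descends to the quotient, where it is generically trivial. This is the no-name lemma (see \cite{Do}), and it gives
\[
U/\PGL_3\sim(Y/\PGL_3)\times\C^{18}.
\]

Next, $Y\times\PP(V)\to Y$ is the projectivization of the $\PGL_3$-linearized bundle with fiber $\Hom(\ell,V)$. Applying the no-name lemma three times, we get
\[
(Y/\PGL_3)\times\C^6\sim\bigl(\PP(R_3^*)\times\PP(V)^4\bigr)/\PGL_3\sim\PP(R_3^*),
\]
because $\PGL_3$ acts simply transitively on quadruples of points in general position. Since $18\ge6$, the proposition follows.
\end{proof}

Propositions \ref{degree one}, \ref{duality} and \ref{quotient} together prove Theorem \ref{main}.

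\begin{remark}
The main component of $\cS^\circ\times_T\cS^\circ$ in the proof of Proposition \ref{irreducible} is birationally a vector bundle over the rational variety $M\times M$. By Proposition \ref{degree one} it dominates $\FF_{21,2}$. So $\FF_{21,2}$ is unirational as well.
\end{remark}

\begin{thebibliography}{99}

\bibitem{D-E-S}Decker, W.; Ein, L.; Schreyer, F.-O.
\textit{Construction of surfaces in $\PP_4$.}
J. Algebraic Geom. \textbf{2} (1993), 185--237.

\bibitem{DT}Di Tullio, D.
\textit{Rationality of the universal K3 surface of genus 8.}
arXiv:2005.11690.

\bibitem{Do}Dolgachev, I. V.
\textit{Rationality of fields of invariants.}
Proc. Sympos. Pure Math. \textbf{46}, Part 2, 3--16, Amer. Math. Soc., 1987.

\bibitem{Dr}Dr\'ezet, J.-M.
\textit{Fibr\'es exceptionnels et vari\'et\'es de modules de faisceaux semi-stables sur $\PP_2(\C)$.}
J. Reine Angew. Math. \textbf{380} (1987), 14--58.

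\bibitem{E-H}Eisenbud, D.; Harris, J.
\textit{Vector spaces of matrices of low rank.}
Adv. Math. \textbf{70} (1988), 135--155.

\bibitem{F-V1}Farkas, G.; Verra, A.
\textit{The universal K3 surface of genus 14 via cubic fourfolds.}
J. Math. Pures Appl. \textbf{111} (2018), 1--20.

\bibitem{F-V2}Farkas, G.; Verra, A.
\textit{The unirationality of the moduli space of K3 surfaces of genus 22.}
Math. Ann. \textbf{380} (2021), 953--973.

\bibitem{G-H-S}Gritsenko, V.; Hulek, K.; Sankaran, G. K.
\textit{The Kodaira dimension of the moduli of K3 surfaces.}
Invent. Math. \textbf{169} (2007), 519--567.

\bibitem{Hu}Huybrechts, D.
\textit{Lectures on K3 surfaces.}
Cambridge University Press, 2016.

\bibitem{H-L}Huybrechts, D.; Lehn, M.
\textit{The geometry of moduli spaces of sheaves.}
Second edition, Cambridge University Press, 2010.

\bibitem{Ki}King, A. D.
\textit{Moduli of representations of finite-dimensional algebras.}
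Quart. J. Math. \textbf{45} (1994), 515--530.

\bibitem{La}Lazarsfeld, R.
\textit{Brill--Noether--Petri without degenerations.}
J. Differential Geom. \textbf{23} (1986), 299--307.

\bibitem{Mu87}Mukai, S.
\textit{On the moduli space of bundles on K3 surfaces. I.}
Vector bundles on algebraic varieties (Bombay, 1984), 341--413, Tata Inst. Fund. Res., 1987.

\bibitem{Mu88}Mukai, S.
\textit{Curves, K3 surfaces and Fano 3-folds of genus $\le10$.}
Algebraic geometry and commutative algebra I, 357--377, Kinokuniya, 1988.

\bibitem{Mu92a}Mukai, S.
\textit{Fano 3-folds.}
London Math. Soc. Lecture Note Ser. \textbf{179} (1992), 255--263.

\bibitem{Mu92b}Mukai, S.
\textit{Polarized K3 surfaces of genus 18 and 20.}
London Math. Soc. Lecture Note Ser. \textbf{179} (1992), 264--276.

\bibitem{Mu96}Mukai, S.
\textit{Curves and K3 surfaces of genus eleven.}
Moduli of vector bundles, 189--197, Dekker, 1996.

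\bibitem{Mu99}Mukai, S.
\textit{Duality of polarized K3 surfaces.}
London Math. Soc. Lecture Note Ser. \textbf{264} (1999), 311--326.

\bibitem{Mu06}Mukai, S.
\textit{Polarized K3 surfaces of genus thirteen.}
Adv. Stud. Pure Math. \textbf{45} (2006), 315--326.

\bibitem{Mu16}Mukai, S.
\textit{K3 surfaces of genus sixteen.}
Adv. Stud. Pure Math. \textbf{70} (2016), 379--396.

\bibitem{Nu}Nuer, H.
\textit{Unirationality of moduli spaces of special cubic fourfolds and K3 surfaces.}
Algebr. Geom. \textbf{4} (2017), 281--289.

\bibitem{P-S-Y}Pavic, N.; Shen, J.; Yin, Q.
\textit{On O'Grady's generalized Franchetta conjecture.}
Int. Math. Res. Not. (2017), no. 16, 4971--4983.

\bibitem{Po}Popescu, S.
\textit{Examples of smooth non-general type surfaces in $\PP^4$.}
Proc. London Math. Soc. \textbf{76} (1998), 257--275.

\end{thebibliography}
\end{document}
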